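\documentclass[10pt]{amsart}
\usepackage{amssymb}

\title[Gelfand--Fuks cohomology in positive characteristic]{Gelfand--Fuks cohomology over the integers and in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\colim}{colim}

\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\Gh}{\widehat{\mathbf{G}}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ot}{\otimes}
\newcommand{\ra}{\longrightarrow}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
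\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
We compute the homology of the formal group of diffeomorphisms of the formal $n$--disc over the integers, for every $n$. In characteristic $p$ it vanishes in all positive degrees. Consequently, in positive degrees the integral homology is a rational vector space, dual to the classical Gelfand--Fuks cohomology. We obtain the same result for coefficients built from tensor fields.
\end{abstract}

\maketitle

\section{Introduction}
This article extends the Gelfand--Fuks theorem to arbitrary characteristic. Let $W_n$ be the Lie algebra of polynomial vector fields in $n$ variables over $\Qq$. Gelfand and Fuks \cite{GF} computed the continuous cohomology of its completion. The answer is the cohomology of the space $X_n$ obtained by restricting the universal principal $U(n)$--bundle to the $2n$--skeleton of $BU(n)$. These classes are the source of the characteristic classes of foliations, such as the Godbillon--Vey class (see \cite{Fuks}).

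The Lie algebra $W_n$ comes from a formal group $\Gh$, the group of infinitesimal diffeomorphisms of the formal $n$--disc, which are allowed to move the origin. Over $\Qq$ the group and the Lie algebra have the same homology. However, $\Gh$ is defined over $\Zz$, and the problem we consider is to find its homology over $\Zz$ and over fields of positive characteristic.

To our knowledge, this has not been done for any $n$, and we have not seen a conjectured answer. The computations in characteristic $p$ known to us concern the Lie algebras of Witt type in low degrees, see for example \cite{Block}, \cite{EFP} and \cite{Viv}. For formal groups, the closest results are those of \cite{CPS} and \cite{FP} on limits of the cohomology of Frobenius kernels of finite dimensional groups. We return to these works in Section \ref{seccomp}.

We give a complete answer (Theorems \ref{modp} and \ref{integral}). For every $n$, every prime $p$ and every $i>0$, we have
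\[H_i(\Gh,\Ff_p)=0,\qquad H_i(\Gh,\Zz)\simeq H_i(X_n,\Qq).\]
Thus no torsion appears, and every integral class of positive degree is infinitely divisible. In particular, any group cocycle representing a non-zero Gelfand--Fuks class has unbounded denominators at every prime. We stress that in characteristic $p$ the homology of a formal group differs from that of its Lie algebra, and we do not compute the latter.

Here is the idea of the proof. In characteristic $p$ the problem reduces to a chain of affine group schemes $K_0\subset K_1\subset\ldots$, and the Frobenius endomorphism $F$ maps $K_r$ onto $K_{r-1}$. We let $F$ act on cohomology, as in the definition of the stable rational cohomology in \cite{CPSK}. This action is nilpotent on $H^{i}(K_r,\Ff_p)$ for $i>0$, since $F^r$ factors through the acyclic group $K_0$. On the other hand, we show that
\[F^*:H^i(K_{r-1},\Ff_p)\ra H^i(K_r,\Ff_p)\]
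is bijective as soon as $p^{r-1}\geqslant (i+1)^2$ (Theorem \ref{stab}). Together, these two facts force the restriction maps in our chain to vanish. The bijectivity is the main point. It holds because polynomial functors applied to the dual of the space of vector fields give modules which are close to being free over the infinitesimal translations.

Section 2 introduces the groups and the modules we work with. Section 3 contains a vanishing theorem based on translations, and Section 4 applies it to the Frobenius morphism and proves the main results. In Section 5 we give an application to denominators, treat a finite dimensional analogue, and discuss the earlier work.

\section{Formal diffeomorphisms and distributions}
In this section we define the homology in question and express its reduction modulo $p$ through rational cohomology. Our reference for the cohomology of affine group schemes is \cite[Part I]{Jan}. The group schemes below are usually not of finite type.

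\subsection{The group and its modules}
We fix $n\geqslant 1$ and write $x=(x_1,\ldots,x_n)$. For a commutative ring $R$, let $\G(R)$ be the set of $n$--tuples of power series
\[g=(g_1,\ldots,g_n),\qquad g_i=\sum_{\alpha}a_{i,\alpha}x^{\alpha}\in R[[x]],\]
with nilpotent constant terms and invertible linear part. It is a group under composition. It contains the translations $\tau_{\varepsilon}(x)=x+\varepsilon$ with $\varepsilon$ nilpotent, the torus $T\simeq\mathbb{G}_m$ of scalings $x\mapsto tx$, and the stabilizer $\G^0$ of the origin. Each element can be written uniquely as $g^0\circ\tau_{\varepsilon}$ with $g^0\in\G^0$.

By \emph{weights} we always mean the weights of $T$. The group acts on functions on itself by conjugation, $(g\varphi)(h)=\varphi(g^{-1}hg)$, so the coordinate $a_{i,\alpha}$ has weight $|\alpha|-1$. In particular, the only coordinates of negative weight are the constant terms.

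Let $\lambda$ be a representation of $\GL_n$ on a finitely generated free Abelian group. Then $\G(R)$ acts on the module $R[[x]]\ot\lambda$ of formal tensor fields by
\[(g^{-1}s)(x)=Dg(x)^{-1}\cdot s(g(x)).\]
Let $V_{\lambda}$ be the graded dual of $\Zz[x]\ot\lambda$. Since $V_{\lambda}\ot R$ is the continuous dual of $R[[x]]\ot\lambda$, the group $\G$ acts on $V_{\lambda}$. The weights of $V_{\lambda}$ are bounded below and have finite multiplicities. For the standard representation $\lambda$ we get the coadjoint module, which is dual to the vector fields. We denote it by $V$. Its weights are at least $-1$.

We will use strict polynomial functors in the sense of \cite{FS}, with finitely generated free values, extended to all free modules by colimits. Recall that such a functor $P$ acts on $R$--linear maps for every commutative ring $R$, compatibly with base change. It is homogeneous of degree $e$ if $P(cf)=c^eP(f)$ for all $c\in R$.

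\begin{definition}
A \emph{tensor module of degree $e\geqslant 1$} is a $\G$--module of the form $P(V_{\lambda})$, where $P$ is a homogeneous strict polynomial functor of degree $e$. We use this notion over $\Zz$ and over $\Ff_p$.
\end{definition}

We write $Z^{\vee}$ for the graded dual of $Z$. For example, the tensor, symmetric, exterior and divided powers of a module of polynomial tensor fields are all of the form $Z^{\vee}$ for a tensor module $Z$.

\subsection{The algebra of distributions}
Let $c_{i,\alpha}$ be the coefficients of $g-\id$. They are coordinates on the formal group $\Gh$ of $\G$ at the identity. Let $\Dist$ be the Abelian group of linear forms on $\Zz[c_{i,\alpha}]$ which vanish on all but finitely many monomials.

The coordinate $c_{i,\alpha}(g\circ h)$ is an integral power series in the coordinates of $g$ and $h$. It has no constant term and it is homogeneous of weight $|\alpha|-1$. Moreover, only finitely many monomials have a given weight and a given degree. Hence convolution makes $\Dist$ an augmented ring, graded by weight. This is the usual algebra of distributions, or hyperalgebra. Applying distributions to matrix coefficients makes a tensor module $Z$ a left $\Dist$--module, and $Z^{\vee}$ a right one.

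\begin{definition}
Let $Z$ be a tensor module over $\Zz$ or the trivial module $\Zz$. For a commutative ring $R$, we define
\[H_i(\Gh,Z^{\vee}\ot R):=\Tor_i^{\Dist\ot R}(Z^{\vee}\ot R,R).\]
For an Abelian group $A$, we define $H^*(\Gh,A)$ as the cohomology of the complex of homomorphisms from the bar complex of $\Dist$ to $A$.
\end{definition}

Thus an $i$--cochain is just a formal power series, with coefficients in $A$, in the coordinates of $i$ group elements.

The algebra $\Dist\ot\Qq$ is a connected cocommutative Hopf algebra whose primitive elements form the Lie algebra $W_n$. By the Cartier--Milnor--Moore theorem it is the enveloping algebra of $W_n$. Hence
\begin{equation}
H_i(\Gh,Z^{\vee}\ot\Qq)\simeq H_i(W_n,Z^{\vee}\ot\Qq).\tag{$\dagger$}
\end{equation}
The graded dual of $H_*(W_n,\Qq)$ is the continuous cohomology of the formal vector fields. So the theorem of Gelfand and Fuks (\cite{GF}, see also \cite[Chapter 2]{Fuks}) says that $H_*(W_n,\Qq)\simeq H_*(X_n,\Qq)$.

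\subsection{Reduction modulo $p$}
We fix a prime $p$, put $k:=\Ff_p$, and consider all groups and modules over $k$. Raising the coefficients to the $p$--th power defines the Frobenius endomorphism $F$ of $\G$. The kernel $\G_r$ of $F^r$ is an affine group scheme with
\[k[\G_r]=k[c_{i,\alpha}]/(c_{i,\alpha}^{p^r}).\]
The weights of this ring are bounded below and have finite multiplicities.

\begin{definition}
Let $L$ be either $T$ or $\G^0$. For $r\geqslant 0$, we put
\[K_r:=(F^r)^{-1}(L)\subset\G.\]
\end{definition}

These are affine group schemes. For $L=\G^0$, the ring $k[K_r]$ is obtained from $k[a_{i,\alpha}]$ by inverting the determinant of the linear part and killing the $p^r$--th powers of the constant terms. For $L=T$, we have $k[K_r]=k[t^{\pm1},b]/(b^{p^r})$, where $t$ is the coefficient of $x_1$ in $g_1$ and $b$ runs over the remaining coefficients of $g-tx$. In both cases we see that, for $r\geqslant 1$,
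\[F:K_r\ra K_{r-1}\]
is faithfully flat with kernel $\G_1$. Unless $L$ is specified, our statements apply to both choices.

\begin{prop}\label{reduction}
Let $L=T$, and let $Z$ be a tensor module over $\Zz$ or the trivial module. Then
\[H_i(\Gh,Z^{\vee}\ot k)\simeq\colim_r H^i(K_r,Z\ot k)^*,\]
where the transition maps are dual to the restriction maps.
\end{prop}
\begin{proof}
The algebra $\Dist\ot k$ is the union of the graded duals of the Hopf algebras $k[\G_r]$. Hence our bar complex is the union of the graded duals of the Hochschild complexes $Z\ot k[\G_r]^{\ot\bullet}$, whose terms have finite dimensional weight spaces. We obtain
\[H_i(\Gh,Z^{\vee}\ot k)\simeq\bigoplus_{w\in\Zz}\colim_r\left(H^i(\G_r,Z\ot k)_w\right)^*.\]
The subgroup $\mu_{p^r}=T\cap\G_r$ acts trivially on the cohomology of $\G_r$, so only the weights divisible by $p^r$ occur there. Therefore the summands with $w\neq0$ vanish. Finally, $K_r=\G_rT$ and $K_r/\G_r$ is a torus, so $H^i(\G_r,Z\ot k)_0=H^i(K_r,Z\ot k)$.
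\end{proof}

\section{Translations and cohomology}
In this section we show that, in any fixed degree, a tensor module has no cohomology over $K_r$ for large $r$. Let $E_r\simeq(\alpha_{p^r})^n$ be the group of translations $\tau_{\varepsilon}$ with all $\varepsilon_i^{p^r}=0$, and let
\[B_r:=E_r\rtimes T\subset K_r.\]
The $E_r$--modules are the modules over the local Frobenius algebra $k[E_r]^*$. Hence the injective ones are the free ones, and this class is closed under direct summands and under tensoring with any module.

\begin{lemma}\label{free}
Let $Y$ be a $B_r$--module which is free over $E_r$ and has all weights greater than $-n(p^r-1)$. Then $H^i(B_r,Y)=0$ for all $i\geqslant0$.
\end{lemma}
\begin{proof}
We have $H^i(B_r,Y)=H^i(E_r,Y)^T$, which vanishes for $i>0$. The socle of $k[E_r]^*$ is spanned by the product of divided powers
\[\partial_1^{(p^r-1)}\cdots\partial_n^{(p^r-1)}.\]
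Since $Y$ is free, $Y^{E_r}$ is the image of this operator. The operator raises weights by $n(p^r-1)$, so all the weights of $Y^{E_r}$ are positive.
\end{proof}

Let $B_r$ act on the polynomial ring $k[z]=k[z_1,\ldots,z_n]$ by $(gf)(z)=f(g^{-1}(z))$. This module is free over $E_r$, and each $z_i$ has weight $-1$. For $e\geqslant1$, let $N_e\subset k[z]$ be the submodule of polynomials of degree less than $e$ in each variable. It contains the constants, and its weights are at least $-n(e-1)$.

A tensor module need not be free over $E_r$. For example, $E_1$ acts trivially on a Frobenius twist. However, it becomes free after tensoring with a module which does not depend on $r$.

\begin{lemma}\label{monic}
Let $Z$ be a tensor module of degree $e$. Then $Z\ot N_e$ is free over $E_r$ for every $r$.
\end{lemma}
\begin{proof}
Write $Z=P(V_{\lambda})$. Let $\xi_i$ be the endomorphism of $V_{\lambda}$ which is the transpose of the multiplication by $x_i$. We have
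\[\tau_{\varepsilon}\,\xi_i\,\tau_{\varepsilon}^{-1}=\xi_i-\varepsilon_i,\qquad \tau_{\varepsilon}\,z_i\,\tau_{\varepsilon}^{-1}=z_i-\varepsilon_i\]
as operators on $V_{\lambda}$ and on $k[z]$ respectively. Hence the $k[z]$--linear endomorphism $z_i-\xi_i$ of $V_{\lambda}\ot k[z]$ commutes with the diagonal action of $E_r$. Since $P$ is compatible with base change, the endomorphism
\[f_i:=P(z_i-\xi_i)\]
of $Z\ot k[z]$ commutes with $E_r$ as well. By homogeneity, $f_i$ is a polynomial of degree $e$ in the single variable $z_i$, whose coefficients are endomorphisms of $Z$ and whose leading coefficient is the identity.

Division with remainder by $f_1$ gives a decomposition of $E_r$--modules
\[Z\ot k[z]=f_1(Z\ot k[z])\oplus\{u\in Z\ot k[z]\ |\ \deg_{z_1}u<e\}.\]
The operator $f_2$ does not involve $z_1$, so it preserves the second summand, and we can divide by $f_2$ there. After $n$ such steps we find that $Z\ot N_e$ is a direct summand of the free $E_r$--module $Z\ot k[z]$.
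\end{proof}

To pass from $B_r$ to $K_r$, we use the induced module $A_r:=\ind_{B_r}^{K_r}k$. It consists of the functions on $K_r$ which are invariant under the right multiplication by $B_r$.

\begin{lemma}\label{induced}
The weights of $A_r$ are non-negative, and for any $K_r$--module $Y$ we have
\[H^*(K_r,Y\ot A_r)\simeq H^*(B_r,Y).\]
\end{lemma}
\begin{proof}
Let $K_r^0:=K_r\cap\G^0$. The multiplication $K_r^0\times E_r\to K_r$ is an isomorphism of schemes, so the restriction map $A_r\to k[K_r^0]$ is injective. The functions in $A_r$ are right $T$--invariant, so $T$ acts on them by conjugation. The weights of the conjugation action on $k[K_r^0]$ are non-negative, which gives the first claim.

The same isomorphism shows that $k[K_r]$ is free over $E_r$. Since $T$ is linearly reductive, the functor $\ind_{B_r}^{K_r}=(-\ot k[K_r])^{B_r}$ is exact. Hence the second claim follows from the tensor identity and Shapiro's lemma.
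\end{proof}

We can now prove the vanishing result. The additional factor $X$ will be needed in the next section.

\begin{prop}\label{vanish}
Let $Z$ be a tensor module of degree $e$, and let $X$ be a $K_r$--module such that all the weights of $Z\ot X$ are at least $-c$. If
\begin{equation}
n(p^r-1)>c+(i+1)\,n(e-1),\tag{$*$}
\end{equation}
then $H^i(K_r,Z\ot X)=0$.
\end{prop}
\begin{proof}
Put $Y:=Z\ot X$. We first prove the analogous statement for $B_r$, allowing $X$ to be any $B_r$--module. We use induction on $i$, the case $i=-1$ being trivial. For $i\geqslant 0$, consider the exact sequence
\[0\ra Y\ra Y\ot N_e\ra Y\ot(N_e/k)\ra0.\]
The middle term is free over $E_r$ by Lemma \ref{monic}. Its weights are at least $-c-n(e-1)$, which is greater than $-n(p^r-1)$ by $(*)$. So it has no cohomology by Lemma \ref{free}, and we get
\[H^i(B_r,Y)\simeq H^{i-1}(B_r,Y\ot(N_e/k)).\]
The inequality $(*)$ does not change when we replace $i$ with $i-1$ and $c$ with $c+n(e-1)$. Hence the right-hand side vanishes by induction.

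For $K_r$ we use induction on $i$ once more, with the exact sequence
\[0\ra Y\ra Y\ot A_r\ra Y\ot(A_r/k)\ra0.\]
By Lemma \ref{induced} and the first part, $H^i(K_r,Y\ot A_r)=0$. Thus $H^i(K_r,Y)$ is a quotient of $H^{i-1}(K_r,Y\ot(A_r/k))$. The weights of $Y\ot(A_r/k)$ are still at least $-c$, so this group vanishes by induction.
\end{proof}

\section{Frobenius morphism and cohomology}
We turn to the trivial coefficients. Since $K_{r-1}\subset K_r$, the Frobenius morphism is an endomorphism of $K_r$, and so it acts on $H^*(K_r,k)$.

\begin{lemma}\label{nilp}
The endomorphism $F^r$ of $K_r$ acts by zero on $H^i(K_r,k)$ for all $i>0$.
\end{lemma}
\begin{proof}
It factors through $K_0=L$, so it is enough to see that $H^i(L,k)=0$. This is clear for $L=T$. For $L=\G^0$ we write $L=\GL_n\ltimes U$, where $U$ consists of the elements with trivial linear part. All the coordinates on $U$ have positive weights, hence $H^j(U,k)$ has positive weights for $j>0$. Since $T$ is central in $\GL_n$, the Hochschild--Serre spectral sequence gives $H^i(L,k)=H^i(\GL_n,k)$. The last group is zero by Kempf's vanishing theorem (see \cite[Chapter II.4]{Jan}).
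\end{proof}

To compare the cohomology of $K_r$ and $K_{r-1}$, we need to understand the contribution of the kernel $\G_1$. Let $\mm$ be the augmentation ideal of $k[\G_1]$. Let $C$ be the part of the normalized Hochschild complex of $\G_1$ lying in positive degrees, so that $C^j=\mm^{\ot j}$ for $j\geqslant1$. Conjugation makes $C$ a complex of $K_r$--modules. We study its hypercohomology by means of the filtration which gives the May spectral sequence (see \cite{May} and \cite[Chapter I.9]{Jan}).

\begin{lemma}\label{kernel}
Let $d\geqslant1$ and $p^{r-1}\geqslant(d+1)^2$. Then $H^i(K_r,C^{\ot m})=0$ for all $i\leqslant d$ and $m\geqslant1$.
\end{lemma}
\begin{proof}
The $\mm$--adic filtration induces a decreasing filtration $\Fil^eC$ by subcomplexes of $K_r$--modules, with $\Fil^1C=C$. It is finite in each cohomological degree and weight.

We have $\mm/\mm^2=V$. The associated graded Hopf algebra of $k[\G_1]$ is the truncated symmetric algebra $\overline{S}(V)=S(V)/(v^p\ |\ v\in V)$, in which $V$ is primitive. Hence
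\[\gr^eC^j=\bigoplus_{\substack{e_1+\cdots+e_j=e\\ e_1,\ldots,e_j\geqslant1}}\overline{S}^{e_1}(V)\ot\cdots\ot\overline{S}^{e_j}(V)\]
is a tensor module of degree $e$.

The complex $\gr C$ computes the positive degree cohomology of a product of copies of $\alpha_p$. The groups $H^{2l}(\alpha_p,k)$ and $H^{2l+1}(\alpha_p,k)$ lie in the polynomial degrees $pl$ and $pl+1$ respectively. By the K\"unneth formula we get
\[H^j(\gr^eC)=0\quad\text{for } e>pj.\]
Therefore $\Fil^{pd+1}C$ is exact in the degrees $\leqslant d$. The same then holds for $(\Fil^{pd+1}C)\ot C^{\ot(m-1)}$, so this complex has no hypercohomology in the degrees $\leqslant d$.

It remains to consider the complexes $(\gr^eC)\ot C^{\ot(m-1)}$ for $1\leqslant e\leqslant pd$. Their terms are sums of the modules $\gr^eC^j\ot\mm^{\ot l}$, placed in degree $j+l\geqslant1$. So it is enough to show that
\[H^i(K_r,\gr^eC^j\ot\mm^{\ot l})=0\quad\text{for } i\leqslant d-1,\ l\leqslant d.\]
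The weights of $\gr^eC^j$ are at least $-e$, and those of $\mm$ are at least $-n(p-1)$. Thus we may take $c=2npd$ in Proposition \ref{vanish}. The inequality $(*)$ holds, since
\[p^r-1\geqslant p(d+1)^2-1>2pd+d(pd-1)\geqslant 2pd+(i+1)(e-1).\qedhere\]
\end{proof}

This gives a stability theorem, whose range does not depend on $n$.

\begin{theorem}\label{stab}
Let $d\geqslant1$ and $p^{r-1}\geqslant(d+1)^2$. Then
\[F^*:H^i(K_{r-1},k)\ra H^i(K_r,k)\]
is bijective for all $i\leqslant d$.
\end{theorem}
\begin{proof}
Let $I$ be an injective resolution of $k$ over $K_r$, and let $J:=I^{\G_1}$. This is a complex of injective $K_{r-1}$--modules, and it contains $k$ as a subcomplex. We put $D:=J/k$.

We first identify the pull-back $F^*D$. Since $K_r/\G_1=K_{r-1}$ is affine, the terms of $I$ are acyclic for $\G_1$. Hence both $F^*J$ and the normalized Hochschild complex $k\oplus C$ map quasi-isomorphically to the total normalized Hochschild complex of $\G_1$ with coefficients in $I$. Both maps are $K_r$--equivariant, and they agree on $k$. So $F^*D$ and $C$ are isomorphic in the derived category of $K_r$--modules, and Lemma \ref{kernel} gives
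\begin{equation}
H^i(K_r,F^*D^{\ot m})=0\quad\text{for } i\leqslant d,\ m\geqslant1.\tag{$**$}
\end{equation}

Let now $Y$ be a bounded below complex of $K_{r-1}$--modules. Then $F^*Y\ot I$ is an injective resolution of $F^*Y$, and its $\G_1$--invariants form the complex of injectives $Y\ot J$. Thus $H^*(K_r,F^*Y)=H^*(K_{r-1},Y\ot J)$, and we obtain the exact sequence
\[H^{i-1}(K_{r-1},Y\ot D)\to H^i(K_{r-1},Y)\xrightarrow{F^*}H^i(K_r,F^*Y)\to H^i(K_{r-1},Y\ot D).\]
We take here $Y=D^{\ot m}$ with $m\geqslant1$, and $i\leqslant d$. By $(**)$, the group $H^i(K_{r-1},D^{\ot m})$ is a quotient of $H^{i-1}(K_{r-1},D^{\ot(m+1)})$. All these complexes lie in non-negative degrees, so induction on $i$ shows that
\[H^i(K_{r-1},D^{\ot m})=0\quad\text{for } i\leqslant d,\ m\geqslant1.\]
The theorem now follows from the same exact sequence with $Y=k$.
\end{proof}

\begin{cor}\label{prozero}
If $i>0$ and $p^r\geqslant(i+1)^2$, then the restriction map
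\[H^i(K_{2r},k)\ra H^i(K_r,k)\]
is zero.
\end{cor}
\begin{proof}
Consider the composite
\[H^i(K_r,k)\xrightarrow{(F^r)^*}H^i(K_{2r},k)\ra H^i(K_r,k).\]
It is induced by the endomorphism $F^r$ of $K_r$, so it is zero by Lemma \ref{nilp}. The first arrow is bijective by Theorem \ref{stab}, applied $r$ times.
\end{proof}

We are now in a position to answer our question in characteristic $p$. We also treat the whole group functor $\G$. Its cohomology over a ring $R$ is defined by the Hochschild complex, whose $i$--cochains are the natural transformations from $\G_R^i$ to the additive group.

\begin{theorem}\label{modp}
For every $n\geqslant 1$ and every prime $p$, the following hold.
\begin{enumerate}
\item $H_i(\Gh,\Ff_p)=0$ for all $i>0$.
\item $H_i(\Gh,Z^{\vee}\ot\Ff_p)=0$ for all $i\geqslant0$ and every tensor module $Z$ over $\Zz$.
\item $H^i(\G_R,R)=0$ for all $i>0$ and every commutative $\Ff_p$--algebra $R$.
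\end{enumerate}
\end{theorem}
\begin{proof}
For the first two items we take $L=T$ and use Proposition \ref{reduction}. In the case of (1), the colimit vanishes by Corollary \ref{prozero}. In the case of (2), its terms vanish for large $r$ by Proposition \ref{vanish} with $X=k$.

For (3) we take $L=\G^0$. On $\Ff_p$--algebras the functor $\G$ is the union of the groups $K_r$. Hence its Hochschild complex over $R$ is the inverse limit of the complexes $k[K_r]^{\ot\bullet}\ot R$, and the transition maps are surjective. We get the Milnor exact sequence
\[0\ra{\varprojlim}^1H^{i-1}(K_r,k)\ot R\ra H^i(\G_R,R)\ra\varprojlim H^i(K_r,k)\ot R\ra0.\]
In degree $0$ the inverse system is constant. In positive degrees both its limit and its first derived limit vanish by Corollary \ref{prozero}.
\end{proof}

Putting all the primes together, we obtain the integral form of the Gelfand--Fuks theorem.

\begin{theorem}\label{integral}
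For every $n\geqslant1$ and $i>0$, there are isomorphisms
\[H_i(\Gh,\Zz)\simeq H_i(W_n,\Qq)\simeq H_i(X_n,\Qq).\]
For every tensor module $Z$ over $\Zz$ and $i\geqslant0$, there is an isomorphism
\[H_i(\Gh,Z^{\vee})\simeq H_i(W_n,Z^{\vee}\ot\Qq).\]
\end{theorem}
\begin{proof}
The bar complexes consist of free Abelian groups. By Theorem \ref{modp} and the Bockstein exact sequence, multiplication by each prime is bijective on the homology groups in question. So these groups do not change after tensoring with $\Qq$, and we conclude by $(\dagger)$ and the theorem of Gelfand and Fuks.
\end{proof}

\begin{example}
Let $b_i$ be the $i$--th reduced Betti number of $X_n$. For any Abelian group $A$ and $i>0$, the universal coefficient theorem gives
\[H^i(\Gh,A)\simeq\Hom(\Qq,A)^{b_i}\oplus\Ext(\Qq,A)^{b_{i-1}}.\]
For $n=1$ we have $X_1=S^3$. Thus the only non-zero integral homology in positive degrees is $H_3(\Gh,\Zz)\simeq\Qq$, which is detected by the Godbillon--Vey class. The only non-zero integral cohomology in positive degrees is $H^4(\Gh,\Zz)\simeq\widehat{\Zz}/\Zz$.
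\end{example}

\section{Applications, analogues and earlier work}
In this section we draw an arithmetic consequence, apply the method to a group scheme of finite type, and place our results among the known ones.

\subsection{Denominators of characteristic classes}
By $(\dagger)$, every rational Gelfand--Fuks class is represented by a cocycle on $\Gh$, that is, by a power series with rational coefficients. The familiar group cocycles related to the Godbillon--Vey class involve the logarithm of the Jacobian, whose expansion has unbounded denominators. Our theorem shows that such denominators can never be removed.

\begin{cor}
Let $i>0$, and let $\varphi$ be a cocycle representing a non-zero class in $H^i(\Gh,\Qq)$. Then, for every prime $p$, the $p$--adic valuations of the coefficients of $\varphi$ are unbounded below.
\end{cor}
\begin{proof}
Otherwise $\varphi$ maps the integral bar complex into $p^{-N}\Zz_{(p)}$ for some $N$. The group $H_i(\Gh,\Zz)$ is divisible by Theorem \ref{integral}, while $p^{-N}\Zz_{(p)}$ has no non-zero divisible subgroup. Hence $\varphi$ vanishes on homology, so its class is zero.
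\end{proof}

\subsection{The truncated polynomial algebra}
Corollary \ref{prozero} gives vanishing only after restriction. For the smallest finite dimensional analogue of $\G$, the use of translations gives vanishing directly. Let $K$ be the automorphism group scheme of $\Lambda:=k[x]/(x^p)$, where $x$ is now a single variable. It is not reduced, and its Lie algebra is the $p$--dimensional Witt algebra.

\begin{prop}
We have $H^i(K,k)=0$ for all $i>0$.
\end{prop}
\begin{proof}
Let $B:=\alpha_p\rtimes T\subset K$ and $A:=\ind_B^Kk$. The group $K$ acts on the space $\mathbb{P}$ of lines in $\Lambda/k$, and $B$ is the stabilizer of the line $[x]$. The orbit of this line is the affine chart on which the coefficient of $x$ is invertible. So $A$ is the coordinate ring of this chart, and the weights of $\overline{A}:=A/k$ are positive.

We claim that $\overline{A}$ is free over $\alpha_p$. The derivation $d/dx$ has a single Jordan block on $\Lambda/k$, so $[x]$ is the only point of $\mathbb{P}$ fixed by $\alpha_p$. The other standard charts do not contain $[x]$. Hence $\alpha_p$ acts freely on them and on their open subsets. Since $H^*(\mathbb{P},\mathcal{O})=k$, the \v{C}ech complex of the standard cover gives a finite exact sequence
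\[0\ra k\ra A\oplus Q^0\ra Q^1\ra Q^2\ra\ldots,\]
where all the modules $Q^j$ are free over $\alpha_p$. Splitting it from the right, we see that $(A\oplus Q^0)/k$ is free. This module contains the injective module $Q^0$ with quotient $\overline{A}$, which proves the claim.

By Lemma \ref{free}, $H^*(B,\overline{A}^{\ot m})=0$ for all $m\geqslant1$. The proof of Lemma \ref{induced} applies to $B\subset K$, so $H^*(K,\overline{A}^{\ot m}\ot A)=0$. Therefore
\[H^i(K,\overline{A}^{\ot m})\simeq H^{i-1}(K,\overline{A}^{\ot(m+1)}),\]
and these groups vanish by induction on $i$. We obtain
\[H^*(K,k)\simeq H^*(K,A)\simeq H^*(\alpha_p,k)^T.\]
It remains to note that $H^i(\alpha_p,k)$ has negative weights for $i>0$.
\end{proof}

\subsection{Comparison with earlier results}\label{seccomp}
For a reductive group $H$ and a finite dimensional module, the rational cohomology of $H$ is the limit of the cohomology of its Frobenius kernels (see \cite{CPS}, \cite{FP} and \cite[Chapter II.4]{Jan}). Together with Kempf's theorem, this gives the analogue of Theorem \ref{modp}(1) for the formal group of $H$. Those arguments rely on the projectivity of the flag variety. Here the corresponding homogeneous space $\G/\G^0$ is a formal disc, and Lemma \ref{monic} takes the place of that geometry. Note that the proofs of Theorem \ref{modp}(1), (2) and of Theorem \ref{integral} do not use Kempf's theorem.

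In characteristic zero, the cohomology of formal vector fields with coefficients in the symmetric powers of the coadjoint module was computed in \cite{GFF}. Theorem \ref{integral} shows that this computation, and any other one with coefficients in a tensor module, determines the integral answer as well.

There is also a topological analogy. Thurston \cite{Thu} showed that the Godbillon--Vey invariant takes all real values, and Milnor's conjecture \cite{Mil} predicts that making a Lie group discrete does not change its homology with finite coefficients. Theorem \ref{integral} may be viewed as a formal counterpart of such divisibility phenomena, although we claim no implication for foliations.

Finally, our argument does not determine the cohomology of an individual Frobenius kernel $\G_r$. Nor does it determine the ordinary cohomology of the modular Witt algebras, whose low degrees were studied in \cite{Block}, \cite{EFP} and \cite{Viv}. As far as we are aware, these two problems are still open.

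\begin{thebibliography}{99}
\bibitem{Block} R.~E. Block, \emph{On the extensions of Lie algebras}, Canad. J. Math. \textbf{20} (1968), 1439--1450.
\bibitem{CPS} E. Cline, B. Parshall and L. Scott, \emph{Cohomology, hyperalgebras, and representations}, J. Algebra \textbf{63} (1980), 98--123.
\bibitem{CPSK} E. Cline, B. Parshall, L. Scott and W. van der Kallen, \emph{Rational and generic cohomology}, Invent. Math. \textbf{39} (1977), 143--163.
\bibitem{EFP} T.~J. Evans, A. Fialowski and M. Penkava, \emph{Restricted cohomology of modular Witt algebras}, Proc. Amer. Math. Soc. \textbf{144} (2016), 1877--1886.
\bibitem{FP} E.~M. Friedlander and B.~J. Parshall, \emph{Limits of infinitesimal group cohomology}, in: Algebraic topology and algebraic $K$-theory, Ann. of Math. Stud. 113, Princeton University Press, 1987, 523--538.
\bibitem{FS} E.~M. Friedlander and A. Suslin, \emph{Cohomology of finite group schemes over a field}, Invent. Math. \textbf{127} (1997), 209--270.
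\bibitem{Fuks} D.~B. Fuks, \emph{Cohomology of infinite-dimensional Lie algebras}, Consultants Bureau, New York, 1986.
\bibitem{GFF} I.~M. Gelfand, B.~L. Feigin and D.~B. Fuks, \emph{Cohomologies of the Lie algebra of formal vector fields with coefficients in its adjoint space and variations of characteristic classes of foliations}, Funct. Anal. Appl. \textbf{8} (1974), 99--112.
\bibitem{GF} I.~M. Gelfand and D.~B. Fuks, \emph{Cohomology of the Lie algebra of formal vector fields}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{34} (1970), 322--337.
\bibitem{Jan} J.~C. Jantzen, \emph{Representations of algebraic groups}, second edition, Math. Surveys Monogr. 107, American Mathematical Society, 2003.
\bibitem{May} J.~P. May, \emph{The cohomology of restricted Lie algebras and of Hopf algebras}, J. Algebra \textbf{3} (1966), 123--146.
\bibitem{Mil} J. Milnor, \emph{On the homology of Lie groups made discrete}, Comment. Math. Helv. \textbf{58} (1983), 72--85.
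\bibitem{Thu} W. Thurston, \emph{Noncobordant foliations of $S^3$}, Bull. Amer. Math. Soc. \textbf{78} (1972), 511--514.
\bibitem{Viv} F. Viviani, \emph{Infinitesimal deformations of restricted simple Lie algebras I}, J. Algebra \textbf{320} (2008), 4102--4131.
\end{thebibliography}

\end{document}
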